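\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ran}{ran}
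\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Localization for the fractional Anderson Hamiltonian]{Localization at all energies for the fractional Anderson Hamiltonian with white noise on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized operator $(-\Delta)^{\alpha/2}+\xi$ on $\R$, where $\xi$ is a white noise of any strength and $\frac34<\alpha<2$, almost surely has pure point spectrum filling the real line, with polynomially decaying eigenfunctions. This includes the half-Laplacian. The same argument gives localization at all energies on $\Z$ for Gaussian potentials and hopping of order $|n-m|^{-a}$ with $a>\frac32$. The earlier theorem of Jak\v{s}i\'c and Molchanov required $a>8$. We combine Dunlap's exponential change of variables for nonlocal operators with a fractional moment expansion between rare barriers.
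\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda=(-\Delta)^{\alpha/2}$, where $\alpha\in(0,2)$, act on functions on $\R$. As a jump operator it reads
\[
\Lambda f(x)=\mathrm{p.v.}\!\int_\R (f(x)-f(y))J(x-y)\,\dif y,\qquad J(x)=c_\alpha|x|^{-1-\alpha}.
\]
Let $\xi$ be a Gaussian white noise on the whole line, with $\E\xi(x)\xi(y)=\sigma^2\delta(x-y)$. Our subject is the spectral type of the fractional Anderson Hamiltonian
\begin{equation}\label{eq:formal}
H=\Lambda+\xi .
\end{equation}
When $\alpha=2$, every state is localized, however small $\sigma$ is. When $\alpha<2$, a particle can jump over any obstacle at a polynomial cost, and there are no transfer matrices. We show that localization at all energies nevertheless persists.

The sum in \eqref{eq:formal} needs an interpretation. Since $\xi$ has regularity just below $-\frac12$, it is a form-bounded perturbation of $\Lambda$ when $\alpha>1$. For $\frac12<\alpha\le1$ the problem is subcritical but needs renormalization. So we choose $\rho\in\cC_{\mathrm c}^\infty$ with $\int\rho=1$, put $\rho_\eps=\eps^{-1}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$, and consider
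\begin{equation}\label{eq:Heps}
H_\eps=\Lambda+\xi_\eps+C_\eps
\end{equation}
on the set of $u\in L^2\cap W^{\alpha/2,2}_\loc$ with $H_\eps u\in L^2$. The constant $C_\eps$ is zero if $\alpha>1$, and is otherwise given by \eqref{eq:Ceps}. It equals $(\sigma^2/\pi)\log(1/\eps)+O(1)$ if $\alpha=1$ and has order $\eps^{\alpha-1}$ if $\alpha<1$.

\begin{thm}\label{thm:main}
Let $\alpha\in(\frac34,2)$ and $\sigma>0$. The operators $H_\eps$ are almost surely self-adjoint. As $\eps\to0$ they converge in probability, in the strong resolvent sense, to a self-adjoint operator $H$ that does not depend on $\rho$. Almost surely, the spectrum of $H$ is $\R$, the space $L^2(\R)$ has an orthonormal basis of eigenfunctions of $H$, and every eigenfunction $\psi$ satisfies
\[
\int_\R(1+|x|)^{2\theta}|\psi(x)|^2\,\dif x<\infty\qquad\text{for all }\theta<\alpha.
\]
\end{thm}

On the lattice there is nothing to renormalize, and we reach a larger range of exponents. We consider probability densities $p$ that are locally absolutely continuous and satisfy
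\begin{equation}\label{eq:density}
\int_{\{p>0\}}\big(|t|+|p'(t)/p(t)|\big)^r\,p(t)\,\dif t<\infty\qquad\text{for all }r\ge1.
\end{equation}
Gaussian densities of any variance are examples.

\begin{thm}\label{thm:lattice}
Let $h_0$ be a Hermitian matrix on $\ell^2(\Z)$ with $|h_0(n,m)|\le C(1+|n-m|)^{-a}$ for some $a>\frac32$. Let $(g_n)$ be i.i.d., with a density of unbounded support satisfying \eqref{eq:density}. Almost surely, $h_0+\operatorname{diag}(g_n)$ has pure point spectrum, and every eigenvector satisfies $\sum_n(1+|n|)^{2\theta}|\psi(n)|^2<\infty$ for all $\theta<a-1$.
\end{thm}

The discrete fractional Laplacian has $a=1+\alpha$, so Theorem~\ref{thm:lattice} covers it for all $\alpha>\frac12$.

For local operators in one dimension, localization at all energies goes back to \cite{GMP77,KS80}; see \cite{DL24} for white noise. The question for power-law hopping was raised in \cite{YO87}. The nonrigorous analysis of \cite{RMS03} predicts complete localization for $a>\frac32$, and different behavior at a band edge for smaller $a$. The closest rigorous result is that of Jak\v{s}i\'c and Molchanov \cite{JM99}, who proved pure point spectrum on $\Z$ for unbounded random potentials and $a>8$. In the range $a<3$ of the fractional Laplacians, the localization results known to us require large disorder or extreme energies \cite{AM93,DMR24}. Bernoulli potentials with rapidly decaying hopping are studied in \cite{LSZ26}.

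As for the construction of \eqref{eq:formal}, Dunlap \cite{Dun20} renormalized the associated parabolic equation for $\alpha=1$ and periodic noise. Ferdinand, Mackowiak and Minguella \cite{FMM26} construct fractional Anderson operators in the full subcritical regime. On the whole space they treat only the massive operator $(m^2-\Delta)^{\alpha/2}$, whose kernel decays exponentially. For the Laplacian on $\R^2$ and $\R^3$, see \cite{HL26}.

Our starting point is the key idea of \cite{Dun20}, itself a nonlocal version of an idea of Hairer and Labb\'e \cite{HL15}. One substitutes $u=\e^Sv$, where $\Lambda S\approx-\xi$, and so trades the singular potential for a change in the jump kernel. In Section~\ref{sec:change} we apply this to the short jumps only, and at the level of quadratic forms, as was done for the Laplacian in \cite{GUZ20,MvZ22}. The error made in cutting a function into pieces then does not involve the noise. This gives, in Section~\ref{sec:analytic}, a \emph{deterministic} resolvent bound once the potential has been raised above a local random level. The coefficients of the transformed form are controlled in Section~\ref{sec:stability}.

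Section~\ref{sec:barrier} contains the proof of localization. As in \cite{SS89,KMP90,JM99}, we use rare intervals on which the potential is high. These barriers divide the line into blocks, and we expand the resolvent over self-avoiding paths of blocks. The blocks are enormous compared with the barriers, so no estimate may depend on their length. Our main new step achieves this by averaging the potential in each block in the direction $d^{-1/2-\delta}$, where $d$ is the distance to the center of the nearest barrier. This direction is square summable uniformly in the length of the block. Crossing a barrier of width $w$ then costs a factor of about $w^{3/2-a}$, which is small precisely when $a>\frac32$.

We do not treat the continuum problem for $\frac12<\alpha\le\frac34$. The argument of Section~\ref{sec:barrier} allows these exponents, but a single change of variables no longer suffices to construct $H$. We also make no claim about bounded potentials, about $a\le\frac32$, or about dynamical localization.

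\section{Preliminaries and notation}\label{sec:prelim}

The letters $C$ and $c$ denote positive deterministic constants whose values may vary. We write $\la x\ra=1+|x|$ and, in the continuum, $a=1+\alpha$. The $L^2$ and operator norms are denoted by $\|\cdot\|$, and the Schatten norms by $\|\cdot\|_r$. Thus $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Let $P_n$ be multiplication by $\mathbf 1_{[n,n+1)}$. We identify a sequence $(V_n)$ with the step function, or the operator, $\sum_nV_nP_n$.

A sequence is \emph{slow} if it is $O(\la n\ra^\tau)$ for every $\tau>0$, and slow functions are defined in the same way. By the Borel--Cantelli lemma, identically distributed random variables with all moments finite almost surely form a slow sequence.

\subsection{Function spaces}
Put $\cW=W^{\alpha/2,2}(\R)$ and $\cC^\gamma=B^\gamma_{\infty,\infty}(\R)$. Multiplication is continuous from $\cC^\gamma\times\cC^{-\beta}$ to $\cC^{-\beta}$ when $0<\beta<\gamma$; see \cite[Chapter 2]{BCD11}.

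\begin{lem}\label{lem:pairing}
If $0<\beta<\alpha/2$, then
\[
|\la Y,v\overline{v'}\ra|\le C\|Y\|_{\cC^{-\beta}}\big(\|v\|_\cW\|v'\|+\|v\|\|v'\|_\cW\big).
\]
\end{lem}
\begin{proof}
The space $\cC^{-\beta}$ is dual to $B^\beta_{1,1}$, which is normed by
\[
\|f\|_{L^1}+\int_{-1}^1|y|^{-1-\beta}\|f(\cdot+y)-f\|_{L^1}\,\dif y.
\]
Take $f=v\overline{v'}$, and use the Cauchy--Schwarz inequality and $\|v(\cdot+y)-v\|\le C|y|^{\alpha/2}\|v\|_\cW$.
\end{proof}

\subsection{The fractional Laplacian}
Fix a smooth even function $\varpi:\R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ near $0$. Put $J_0=\varpi J$ and $J_1=J-J_0$, and let $\Lambda_0$ be the jump operator with kernel $J_0$. Then $\Lambda=\Lambda_0-T$, where $Tf=J_1*f-\|J_1\|_{L^1}f$ is bounded and self-adjoint, and
\begin{equation}\label{eq:T}
\|P_nTP_m\|\le C\la n-m\ra^{-a}.
\end{equation}
The symbol of $\Lambda_0$ is $\mu(k)=\int(1-\cos ky)J_0(y)\,\dif y$. It is smooth and positive for $k\ne0$. At infinity it equals $|k|^\alpha-\|J_1\|_{L^1}$, up to a term that decays rapidly with all its derivatives.

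\begin{lem}\label{lem:G}
There are compactly supported real functions $G$ and $F$, with $F$ smooth, such that $\Lambda_0G=\delta+F$ and $|\widehat G(k)|\le C\la k\ra^{-\alpha}$.
\end{lem}
\begin{proof}
The function $(1-\varpi)/\mu$ is a symbol of order $-\alpha$. Its inverse Fourier transform $G_0$ therefore agrees with a Schwartz function outside any neighborhood of $0$. Take $G=\varpi G_0$. Then $G-G_0$ and $\Lambda_0G_0-\delta$ are Schwartz functions, and $\Lambda_0G$ has compact support.
\end{proof}

\subsection{Averaging estimates}
In this subsection the $P_n$ may be any mutually orthogonal projections on a separable Hilbert space. We quote two results. The first is \cite[Lemma 3.1]{AENSS06}: if $\mathcal A$ is bounded with $\Im\mathcal A\ge0$, and $M_1,M_2$ are Hilbert--Schmidt, then
\begin{equation}\label{eq:weak}
\big|\{v\in\R:\|M_1(\mathcal A-v+\ii0)^{-1}M_2\|_2>r\}\big|\le C\|M_1\|_2\|M_2\|_2/r
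\end{equation}
with a universal constant $C$. The second is a consequence of spectral averaging \cite[Section 4]{CH94}: if $H^0$ is self-adjoint, $P$ is an orthogonal projection, and $\mathcal N\subset\R$ is a Borel set of Lebesgue measure zero, then
\begin{equation}\label{eq:specav}
\mathbf 1_{\mathcal N}(H^0+vP)P=0\qquad\text{for Lebesgue-almost every }v.
\end{equation}

Averaging along a single direction is a familiar device for Gaussian potentials \cite{FHLM97}. We need a version for product measures. The \emph{Fisher information} of an absolutely continuous density $\pi$ is $\int(\pi')^2/\pi$.

\begin{lem}\label{lem:average}
Let $I$ be finite. Let $(t_n)_{n\in I}$ be independent, with compactly supported, absolutely continuous densities $\pi_n$ of Fisher information $Z_n$. Let $W_n>0$, and define $\Theta=\sum t_nP_n$ and $W=\sum W_nP_n$ on $\bigoplus_{n\in I}\ran P_n$. Suppose that $\Gamma$ is deterministic and bounded, that $\Im\Gamma\ge0$, and that $\Theta-\Gamma$ is almost surely invertible. Then, for $s\in(0,1)$ and deterministic $M_1,M_2$,
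\[
\E\|M_1(\Theta-\Gamma)^{-1}M_2\|_2^s\le C_s\Big(\sum_{n\in I}W_n^{-4}Z_n\Big)^{s/2}\|M_1W\|_2^s\|WM_2\|_2^s .
\]
\end{lem}
\begin{proof}
Write the points of $\R^I$ as $y+v\mathbf u$, where $\mathbf u=(W_n^{-2})$ and $y\in\mathbf u^\perp$. Normalize $\dif y$ so that $\dif y\,\dif v$ is Lebesgue measure. On each line,
\[
(\Theta-\Gamma)^{-1}=-W(\mathcal A-v)^{-1}W,\qquad\mathcal A=W\Big(\Gamma-\sum y_nP_n\Big)W.
\]
Let $\pi=\prod\pi_n$. By \eqref{eq:weak}, the probability that $\|M_1(\Theta-\Gamma)^{-1}M_2\|_2>r$ is at most
\[
\frac{C\|M_1W\|_2\|WM_2\|_2}{r}\int\sup_v\pi(y+v\mathbf u)\,\dif y.
\]
The last integral is at most $\int|\partial_{\mathbf u}\pi|=\E|\sum_nW_n^{-2}(\pi_n'/\pi_n)(t_n)|$. The summands are independent and centered, so this is at most $(\sum W_n^{-4}Z_n)^{1/2}$. Integrating the tail bound proves the lemma.
\end{proof}

\section{The change of variables}\label{sec:change}

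Let $S$ be a continuous real function, and let $Y\in\cC^{-\beta}_\loc$ be real, where $0<\beta<\alpha/2$. Put $\cD=\e^S\cW_\loc$, and let $\cD_{\mathrm c}$ be the set of its compactly supported elements. For $f=\e^Sv$ and $f'=\e^Sv'$ in $\cD$, at least one of which lies in $\cD_{\mathrm c}$, define
\begin{equation}\label{eq:q}
q(f,f')=\frac12\iint\e^{S(x)+S(y)}(v(x)-v(y))\overline{(v'(x)-v'(y))}J_0(x-y)\,\dif x\,\dif y+\la Y,v\overline{v'}\ra .
\end{equation}
We abbreviate $q(f)=q(f,f)$.

If $\alpha>1$, we take $S_\eps=0$ and $Y_\eps=\xi_\eps$. If $\alpha\le1$, we follow \cite{Dun20}. Put $S_\eps=-G*\xi_\eps$ and $S_\eps(y,x)=S_\eps(y)-S_\eps(x)$, and define
\begin{align}
C_\eps&=\frac12\int\E S_\eps(y,0)^2J_0(y)\,\dif y=\frac{\sigma^2}{2\pi}\int\mu(k)|\widehat G(k)|^2|\widehat\rho(\eps k)|^2\,\dif k,\label{eq:Ceps}\\
U_\eps(x)&=\frac12\int\big[S_\eps(y,x)^2-\E S_\eps(y,x)^2\big]J_0(x-y)\,\dif y,\notag\\
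\widetilde U_\eps(x)&=\int\big[\e^{S_\eps(y,x)}-1-S_\eps(y,x)-\tfrac12S_\eps(y,x)^2\big]J_0(x-y)\,\dif y,\notag\\
Y_\eps&=-\e^{2S_\eps}\big(F*\xi_\eps+U_\eps+\widetilde U_\eps\big).\label{eq:Yeps}
\end{align}
The asymptotics of $C_\eps$ stated in the introduction follow from $\mu(k)|\widehat G(k)|^2=|k|^{-\alpha}+O(|k|^{-2\alpha})$ as $|k|\to\infty$.

\begin{lem}\label{lem:change}
For $\eps>0$, the form \eqref{eq:q} built from $(S_\eps,Y_\eps)$ equals $\la(\Lambda_0+\xi_\eps+C_\eps)f,f'\ra$.
\end{lem}
\begin{proof}
Only $\alpha\le1$ needs an argument. Put $h=\e^{S_\eps}$ and indicate arguments by subscripts. We have
\[
(f_x-f_y)\overline{(f'_x-f'_y)}=h_xh_y(v_x-v_y)\overline{(v'_x-v'_y)}+(h_x-h_y)(h_xv_x\overline{v'_x}-h_yv_y\overline{v'_y}).
\]
The integral of the last term against $\frac12J_0(x-y)$ is $\int h(\Lambda_0h)v\overline{v'}$. Moreover,
\[
h^{-1}\Lambda_0h=\Lambda_0S_\eps-C_\eps-U_\eps-\widetilde U_\eps,\qquad\Lambda_0S_\eps=-\xi_\eps-F*\xi_\eps.
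\]
Hence $h\Lambda_0h+h^2(\xi_\eps+C_\eps)=Y_\eps$.
\end{proof}

The next lemma contains the nonlocal IMS formula; compare \cite{FLS08}. What matters for us is that neither $S$ nor $Y$ appears in the last term of \eqref{eq:IMS}.

\begin{lem}\label{lem:IMS}
If $\chi$ is real, Lipschitz and compactly supported, and $f,f'\in\cD$, then
\begin{align}
q(\chi f)&=\Re q(f,\chi^2f)+\frac12\iint(\chi_x-\chi_y)^2f_x\overline{f_y}\,J_0(x-y)\,\dif x\,\dif y,\label{eq:IMS}\\
q(f,\chi f')-q(\chi f,f')&=\frac12\iint\e^{S_x+S_y}(\chi_x-\chi_y)\big[(v_x-v_y)\overline{v'_x}-v_x\overline{(v'_x-v'_y)}\big]J_0(x-y)\,\dif x\,\dif y.\label{eq:comm}
\end{align}
\end{lem}
\begin{proof}
In both identities the terms containing $Y$ cancel. For \eqref{eq:IMS}, note that
\[
|\chi_xv_x-\chi_yv_y|^2-\Re\big[(v_x-v_y)\overline{(\chi_x^2v_x-\chi_y^2v_y)}\big]=(\chi_x-\chi_y)^2\Re(v_x\overline{v_y}),
\]
and that $\e^{S_x+S_y}v_x\overline{v_y}=f_x\overline{f_y}$. Expanding the integrands gives \eqref{eq:comm} in the same way.
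\end{proof}

\section{Analytic estimates}\label{sec:analytic}

This section is deterministic, and $\alpha\in(\frac34,2)$. Put $\Delta_n=[n-5,n+5]$. Fix a smooth function $\zeta$ that equals $1$ on $\Delta_0$ and is supported in $[-6,6]$, and define
\begin{equation}\label{eq:Nn}
N_n=2+\exp\|S\|_{L^\infty(\Delta_n)}+\|\zeta(\cdot-n)Y\|_{\cC^{-\beta}}.
\end{equation}
We call $(S,Y)$ \emph{admissible} if $(N_n)$ is slow, and we assume this throughout the section.

Let $V$ be a slow real function. For $u\in\cD\cap L^2$ and $f\in L^2$, we write $H^\flat(V)u=f$ if
\begin{equation}\label{eq:weakeq}
q(u,\varphi)+\la Vu,\varphi\ra=\la f,\varphi\ra\qquad\text{for all }\varphi\in\cD_{\mathrm c}.
\end{equation}
This defines an operator $H^\flat(V)$, and we put $H(V)=H^\flat(V)-T$. Clearly $H(V+V')=H(V)+V'$ for bounded $V'$.

\begin{lem}\label{lem:local}
If $f=\e^Sv\in\cD$ is supported in $[n-3,n+3]$, then
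\begin{equation}\label{eq:coercive}
q(f)\ge N_n^{-C}\|v\|_\cW^2-N_n^C\|f\|^2.
\end{equation}
If $u\in\cD$ satisfies the equation in \eqref{eq:weakeq} for all $\varphi$ supported in $[n-3,n+3]$, then
\begin{equation}\label{eq:cacc}
\|\e^{-S}u\|_{W^{\alpha/2,2}(n-2,n+2)}\le N_n^C\big(\|u\|_{L^2(\Delta_n)}+\|f-Vu\|_{L^2(\Delta_n)}\big).
\end{equation}
\end{lem}
\begin{proof}
The first term of $q(f)$ is at least $N_n^{-2}(c\|v\|_\cW^2-C\|v\|^2)$. By Lemma~\ref{lem:pairing}, the second is at most $CN_n\|v\|_\cW\|v\|$ in absolute value. Since $\|v\|\le N_n\|f\|$ and $N_n\ge2$, Young's inequality gives \eqref{eq:coercive}.

Now take a smooth $\chi$ that equals $1$ on $[n-2,n+2]$ and is supported in $[n-3,n+3]$. As $\int y^2J_0(y)\,\dif y<\infty$, \eqref{eq:IMS} gives
\[
q(\chi u)\le\Re\la f-Vu,\chi^2u\ra+C\|u\|^2_{L^2(\Delta_n)}.
\]
Combining this with \eqref{eq:coercive} proves \eqref{eq:cacc}.
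\end{proof}

The proof of \eqref{eq:coercive} applies on any compact interval $I$. Thus $q$ is closed and bounded below on the elements of $\cD$ supported in $I$.

\begin{prop}\label{prop:sa}
The operators $H^\flat(V)$ and $H(V)$ are self-adjoint. Suppose further that $(S_i,Y_i)$ are admissible pairs converging to $(S,Y)$ in $L^\infty_\loc\times\cC^{-\beta}_\loc$, and that $V_i$ are slow functions, locally bounded uniformly in $i$, converging to $V$ almost everywhere. Then the associated operators $H_i(V_i)$ converge to $H(V)$ in the strong resolvent sense.
\end{prop}
\begin{proof}
Let $H^\flat(V)u=f$ and $H^\flat(V)u'=f'$. Apply \eqref{eq:comm} to $u,u'$ with $\chi=\varpi(\cdot/L)$. The left side is $\la f,\chi u'\ra-\la\chi u,f'\ra$. By the Cauchy--Schwarz inequality, the right side is at most
\[
\frac CL\sum_{|n|\le L+2}N_n^2\,\|\e^{-S}u\|_{W^{\alpha/2,2}(n-2,n+2)}\|\e^{-S}u'\|_{W^{\alpha/2,2}(n-2,n+2)}
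\]
in absolute value. By \eqref{eq:cacc} and the slowness of $(N_n)$ and $V$, this tends to $0$ as $L\to\infty$. So $H^\flat(V)$ is symmetric.

Next let $z=\pm\ii$ and $f\in L^2$. The form $q+V$ on functions supported in $[-L,L]$ defines a self-adjoint operator on $L^2(-L,L)$. Let $u_L$ be its resolvent at $z$ applied to $f$. Then $\|u_L\|\le\|f\|$, and by \eqref{eq:cacc} the functions $\e^{-S}u_L$ are bounded in $\cW_\loc$ as $L\to\infty$. A weak limit point $u$ solves $(H^\flat(V)-z)u=f$. Thus $H^\flat(V)\pm\ii$ are onto. Together with symmetry, this shows that $H^\flat(V)$ is densely defined and self-adjoint. Since $T$ is bounded, so is $H(V)$.

Finally, put $u_i=(H_i(V_i)-\ii)^{-1}f$. Again $\|u_i\|\le\|f\|$, and \eqref{eq:cacc} bounds $\e^{-S_i}u_i$ in $\cW_\loc$. Along a subsequence, $u_i\rightharpoonup u$ in $L^2$ and $\e^{-S_i}u_i\rightharpoonup\e^{-S}u$ in $\cW_\loc$. Test the equation for $u_i$ against $\e^{S_i}v'$, where $v'\in\cW$ has compact support. By \eqref{eq:q} and Lemma~\ref{lem:pairing}, each term passes to the limit, so $u=(H(V)-\ii)^{-1}f$. Therefore the whole sequence converges weakly. Since $\|u_i\|^2=\Im\la u_i,f\ra\to\Im\la u,f\ra=\|u\|^2$, it converges strongly.
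\end{proof}

We now show that raising the potential by a local amount removes all dependence on $(S,Y)$ from the resolvent bounds. The weighted estimate in the proof is of Agmon--Combes--Thomas type.

\begin{prop}\label{prop:resolvent}
There is a constant $C_1$ such that the following holds with $X_n=(N_n\vee N_{n+1})^{C_1}$. For each $E_0$ there is an $A$, independent of $(S,Y)$, such that if $V$ is a slow sequence with $V_n\ge X_n+A$ for all $n$, then
\[
\|P_n(H(V)-z)^{-1}P_m\|_2\le\la n-m\ra^{-a}\qquad\text{for all }n,m\in\Z\text{ and }|z|\le E_0.
\]
\end{prop}
\begin{proof}
Let $h_n$ be the operator on $L^2(n-1,n+1)$ defined by $q$. By \eqref{eq:coercive} and the min-max principle, its $i$th eigenvalue is at least $N_n^{-C}i^\alpha-N_n^C$. Since $1/\alpha<\frac32$, we have, for $B\ge1$,
\[
\sum_{i\ge1}(N_n^{-C}i^\alpha+B)^{-3/2}\le C N_n^{C/\alpha}B^{1/\alpha-3/2}.
\]
So we can choose $C_1$ such that $\tilde h_n=h_n+N_n^{C_1}$ is positive and $\|\tilde h_n^{-1/2}\|_3\le1$.

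Choose smooth functions $\chi_n=\chi_0(\cdot-n)$, supported in $[n-1,n+1]$, with $\sum\chi_n^2=1$. On the support of $\chi_n$ we have $V\ge N_n^{C_1}+A$. Let $u$ be in the domain of $H^\flat=H^\flat(V)$, and let $\psi$ be bounded and $1$-Lipschitz. Apply \eqref{eq:IMS} with $\chi=\chi_n\e^\psi$ and sum over $n$. This gives
\begin{equation}\label{eq:agmon}
\sum_n\|\tilde h_n^{1/2}\chi_n\e^\psi u\|^2+(A-C)\|\e^\psi u\|^2\le\Re\la H^\flat u,\e^{2\psi}u\ra .
\end{equation}

Take $A\ge2C$. With $\psi=0$, \eqref{eq:agmon} shows that $R^\flat=(H^\flat)^{-1}$ exists and is positive, and that $\chi_n(R^\flat)^{1/2}$ is the product of $\tilde h_n^{-1/2}$ and a contraction. As $P_n=P_n(\chi_n^2+\chi_{n+1}^2)$, we get $\|P_n(R^\flat)^{1/2}\|_3\le2$, and so $\|P_nR^\flat P_m\|_{3/2}\le4$. With $\psi(x)=|x-m|\wedge|n-m|$, \eqref{eq:agmon} gives $\|P_nR^\flat P_m\|\le CA^{-1}\e^{-|n-m|}$. Using $\|M\|_2^2\le\|M\|_{3/2}^{3/2}\|M\|^{1/2}$, we conclude that
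\[
\|P_nR^\flat P_m\|_2\le CA^{-1/4}\e^{-|n-m|/4}.
\]
Now expand $(H(V)-z)^{-1}=\sum_{r\ge0}R^\flat((T+z)R^\flat)^r$. By \eqref{eq:T} and the inequality
\[
\sum_i\la n-i\ra^{-a}\la i-m\ra^{-a}\le C\la n-m\ra^{-a},
\]
the series converges and obeys the claimed bound when $A$ is large enough in terms of $E_0$.
\end{proof}

\section{Stability of the coefficients of the transformed form}\label{sec:stability}

The decomposition \eqref{eq:Yeps} and the estimates in this section adapt those of \cite[Section 5]{Dun20}, where $\alpha=1$.

\begin{prop}\label{prop:coeff}
Let $\alpha\in(\frac34,2)$. There is a $\beta\in(0,\alpha/2)$ such that $(S_\eps,Y_\eps)$ converges in probability in $L^\infty_\loc\times\cC^{-\beta}_\loc$ to a pair $(S,Y)$ that does not depend on $\rho$. For each of these pairs, the sequence \eqref{eq:Nn} is stationary and has all moments finite. For the limit, $N_n$ depends only on the noise within a bounded distance of $n$.
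\end{prop}
\begin{proof}
If $\alpha>1$, take $\beta\in(\frac12,\alpha/2)$ and use the standard regularity of white noise. So let $\alpha\le1$. Since $\alpha>\frac34$, we can choose $\beta$ and $\gamma$ with
\[
1-\alpha<\beta<\gamma<\alpha-\tfrac12,\qquad3\gamma>\alpha.
\]
In particular, $\beta<\alpha/2$. Let $\kappa>0$ be small. We will use the bound $|\widehat\rho(\eps k)-1|^2\le C\eps^\kappa\la k\ra^\kappa$.

The stationary Gaussian field $S_\eps$ has spectral density at most $C\la k\ra^{-2\alpha}$. If $S=-G*\xi$, then $S_\eps-S$ has spectral density at most $C\eps^\kappa\la k\ra^{-2\alpha+\kappa}$. By Kolmogorov's criterion, $S_\eps\to S$ in probability in $\cC^\gamma_\loc$. The local $\cC^\gamma$ norms have Gaussian tails by Fernique's theorem. Similarly, $F*\xi_\eps\to F*\xi$ in $L^\infty_\loc$, and the local norms have all moments.

Let $f(t)=\e^t-1-t-t^2/2$, so that $|f(t)|\le|t|^3\e^{|t|}$ and $|f'(t)|\le t^2\e^{|t|}$. Since $\int|y|^{3\gamma}J_0(y)\,\dif y<\infty$, the map $S_\eps\mapsto\widetilde U_\eps$ is continuous from $\cC^\gamma_\loc$ to $L^\infty_\loc$. Its local bound grows at most exponentially in the local norm of $S_\eps$. So $\widetilde U_\eps$ converges, and its local norms have all moments.

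The field $U_\eps$ is stationary and belongs to the second Wiener chaos. By Wick's formula, its spectral density at frequency $\ell$ is a constant multiple of
\[
\int\big|\Omega(k,\ell-k)\,\widehat G(k)\widehat G(\ell-k)\,\widehat\rho(\eps k)\widehat\rho(\eps(\ell-k))\big|^2\,\dif k,
\]
where $\Omega(k,k')=\int(\e^{\ii ky}-1)(\e^{\ii k'y}-1)J_0(y)\,\dif y$. The Cauchy--Schwarz inequality gives $|\Omega(k,k')|^2\le4\mu(k)\mu(k')$. The spectral density is therefore at most
\[
C\int\la k\ra^{-\alpha+\kappa}\la\ell-k\ra^{-\alpha+\kappa}\,\dif k\le C\la\ell\ra^{1-2\alpha+2\kappa}.
\]
The spectral density of $U_\eps-U_{\eps'}$ satisfies the same bound with an extra factor $(\eps\vee\eps')^\kappa$. For a Schwartz function $\eta$, put $\eta_x^\lambda=\lambda^{-1}\eta((\cdot-x)/\lambda)$, where $\lambda\le1$. We obtain
\[
\E|U_\eps(\eta^\lambda_x)|^2\le C\lambda^{2\alpha-2-2\kappa},\qquad\E|(U_\eps-U_{\eps'})(\eta^\lambda_x)|^2\le C(\eps\vee\eps')^\kappa\lambda^{2\alpha-2-2\kappa}.
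\]
Take $\kappa<\beta-(1-\alpha)$. Gaussian hypercontractivity and the Besov embedding show that the local $\cC^{-\beta}$ norms of $U_\eps$ have all moments, and that $U_\eps$ converges in these norms in every $L^r(\Prob)$. The kernel of the limit is obtained by replacing $\widehat\rho$ with $1$, so it does not depend on $\rho$.

As $\gamma>\beta$, we may multiply by $\e^{2S_\eps}$ in \eqref{eq:Yeps}. This proves the convergence and the moment bounds. The last assertion holds because $G$, $F$ and $J_0$ have compact support.
\end{proof}

All of these pairs are thus almost surely admissible. From now on $H(V)$ is built from the limiting pair, and $H=H(0)$.

\begin{cor}\label{cor:conv}
Each $H_\eps$ is almost surely self-adjoint. If $V$ is a possibly random slow sequence, then the operators obtained by adding $\rho_\eps*V$ to the potential in \eqref{eq:Heps} converge to $H(V)$ in probability, in the strong resolvent sense.
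\end{cor}
\begin{proof}
By Lemma~\ref{lem:change}, these are the operators of Section~\ref{sec:analytic} for the pair $(S_\eps,Y_\eps)$ and the potential $\rho_\eps*V$. Apply Proposition~\ref{prop:sa} along subsequences on which the convergence in Proposition~\ref{prop:coeff} is almost sure.
\end{proof}

\section{The barrier argument}\label{sec:barrier}

We prove a criterion that implies both main theorems. Let $(P_n)_{n\in\Z}$ be orthogonal projections on a separable Hilbert space, mutually orthogonal and summing to the identity. Put $\mathsf x=\sum_n\la n\ra P_n$.

\begin{thm}\label{thm:criterion}
Let $a>\frac32$. Let $(g_n)$ be i.i.d., with a density $p$ that satisfies \eqref{eq:density} and whose support is unbounded above. Suppose we are given, jointly independent of $g$, a random measurable family of self-adjoint operators $\sH(V)$ indexed by slow real sequences, and a stationary sequence $(X_n)$ with finite range of dependence and all moments finite. Assume that the following hold almost surely.
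\begin{enumerate}
\item[(a)] We have $\sH(V+V')=\sH(V)+V'$ for bounded $V'$. If $V^i\to V$ pointwise, then $\sH(V^i)\to\sH(V)$ in the strong resolvent sense.
\item[(b)] For each $E_0$ there is a deterministic $A$ such that, if $V_n\ge X_n+A$ for all $n$, then $\|P_n(\sH(V)-z)^{-1}P_m\|_2\le\la n-m\ra^{-a}$ for all $n,m$ and $|z|\le E_0$.
\end{enumerate}
Then almost surely $\sH(g)$ has pure point spectrum, and $\|\mathsf x^\theta\psi\|<\infty$ for every eigenvector $\psi$ and every $\theta<a-1$.
\end{thm}

Fix $E_0$, the corresponding $A$, and $\theta\in(0,a-1)$. Choose $\delta>0$, $s\in(0,1)$ and $\nu$ such that
\begin{equation}\label{eq:param}
bs>1,\quad\text{where }b=a-\tfrac12-\delta,\qquad\text{and}\qquad\theta s+\tfrac12<\nu<as-\tfrac12.
\end{equation}
This is the only place where we use $a>\frac32$. Note that $(a-\theta)s>1$.

\subsection{Cut points}
The barriers must be located without using up the randomness that we will average over. Let $(\omega_n)$ be i.i.d., independent of everything else, with density $\phi(t)\propto\exp(-1/(1-t^2))$ on $(-1,1)$. Put $k_n=g_n-\omega_n$, and let $\cF$ be generated by $\sH$, $X$ and $k$. Given $\cF$, the $g_n$ are independent, and $g_n$ has density proportional to $p(\cdot)\phi(\cdot-k_n)$. In particular, $|g_n-k_n|\le1$. Define
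\[
V_n=(X_n+A)\vee(k_n+2),\qquad t_n=\frac1{V_n-g_n}\in(0,1].
\]
Given $\cF$, the variable $t_n$ has a compactly supported, absolutely continuous density. By a change of variables, its Fisher information is
\[
Z_n=\E\bigg[\Big(t_n^{-2}\Big(\frac{p'}p(g_n)+\frac{\phi'}\phi(\omega_n)\Big)-2t_n^{-1}\Big)^2\,\bigg|\,\cF\bigg].
\]
This is a fixed function of $(X_n,k_n)$. It has all moments, by \eqref{eq:density} and the inequalities of Jensen and H\"older.

Let $w$ be a large integer, to be fixed in Lemma~\ref{lem:norm}. We call $c\in\Z$ a \emph{cut point} if
\begin{equation}\label{eq:cut}
k_n\ge X_n+A+1\ \text{ for }|n-c|\le w,\qquad Z_n\le|n-c|^\delta\ \text{ for }|n-c|>w.
\end{equation}

\begin{lem}\label{lem:cut}
If $w$ is large enough, then almost surely, for every $\tau\in(0,1)$, the interval $[N,N+|N|^\tau]$ contains a cut point for all but finitely many $N\in\Z$.
\end{lem}
\begin{proof}
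By a union bound, the second condition in \eqref{eq:cut} has probability at least $\frac12$ when $w$ is large. It does not involve $(k_n)_{|n-c|\le w}$. These variables are independent of $X$ and of the other $k_n$, and they are unbounded above. Hence \eqref{eq:cut} has probability $p_0>0$.

Fix $\tau$ and put $r=|N|^{\tau/2}$. Call $c$ a candidate if the inequalities \eqref{eq:cut} hold for $|n-c|\le r$. The interval contains at least a constant multiple of $r$ points whose candidacies are independent, each having probability at least $p_0$. By the Borel--Cantelli lemma, it contains a candidate $c$ once $|N|$ is large. If $|n-c|>r$, then $\la n\ra\le C|n-c|^{2/\tau}$. As $(Z_n)$ is slow, it follows that $Z_n\le|n-c|^\delta$ for all such $n$ once $|N|$ is large. So $c$ is a cut point.
\end{proof}

Let $d_n$ be the distance from $n$ to the set of cut points, and let $B=\{n:d_n\le w\}$ be the union of the barriers. The maximal intervals $I_j$ of $\Z\setminus B$ are the \emph{blocks}. Put
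\[
\Pi_j=\sum_{n\in I_j}P_n,\qquad x_j=1+\dist(0,I_j),\qquad W_n=d_n^{1/4+\delta/2}.
\]
All of these objects are $\cF$-measurable. Below, $\tau>0$ is arbitrarily small, and $C'$ denotes a finite $\cF$-measurable constant that may depend on $\tau$ and $w$. Lemma~\ref{lem:cut} gives
\begin{equation}\label{eq:geometry}
|I_j|+\max_{n\in I_j}d_n\le C'x_j^\tau.
\end{equation}
For $n\notin B$ we have $Z_n\le d_n^\delta$, and $d_n$ takes each value at most twice on a block. Therefore
\begin{equation}\label{eq:uniform}
\sum_{n\in I_j}W_n^{-4}Z_n\le2\sum_{d\ge1}d^{-1-\delta},
\end{equation}
whatever the length of $I_j$ and the value of $w$.

\subsection{Expansion over paths of blocks}
Let $\E'$ denote conditional expectation given $\cF$ and $(g_n)_{n\in B}$. Under $\E'$, the variables $(t_n)_{n\notin B}$ remain independent, with Fisher informations $Z_n$. Define $V^+_n=g_n$ for $n\in B$ and $V^+_n=V_n$ for $n\notin B$. Then $V^+$ is slow and $V_n^+\ge X_n+A$ for all $n$. Fix $z$ with $|z|\le E_0$ and $\Im z>0$, and put $K=(\sH(V^+)-z)^{-1}$. This operator is deterministic under $\E'$, and (b) gives
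\begin{equation}\label{eq:K}
\|P_nKP_m\|_2\le\la n-m\ra^{-a}.
\end{equation}

For a finite set $\cJ$ of blocks, let $R^\cJ$ be the resolvent at $z$ of the operator whose potential is $g_n$ on the blocks in $\cJ$ and $V_n^+$ elsewhere. By (a), $R^\cJ$ converges strongly to $R(z)=(\sH(g)-z)^{-1}$ as $\cJ$ exhausts the blocks.

Put $\Pi_\cJ=\sum_{j\in\cJ}\Pi_j$ and $\Theta=\sum_nt_nP_n$. On $\ran\Pi_\cJ$, the operator $\Theta$ is invertible and $\Pi_\cJ K\Pi_\cJ$ is compact. Also, $\Im\la Kf,f\ra=(\Im z)\|Kf\|^2>0$ for $f\ne0$. By the Fredholm alternative, $\Pi_\cJ(\Theta-K)\Pi_\cJ$ is invertible on $\ran\Pi_\cJ$. Call its inverse $\cT^\cJ$, extended by zero. Since $V_n^+-g_n=t_n^{-1}$ on the blocks, the resolvent identity gives
\begin{equation}\label{eq:Tmatrix}
R^\cJ=K+K\cT^\cJ K.
\end{equation}

For $j\ne l$ define
\[
\kappa_{jl}=\Big(\sum_{n\in I_j}\sum_{m\in I_l}\frac{W_n^2W_m^2}{\la n-m\ra^{2a}}\Big)^{s/2},
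\]
and put $\kappa_{jj}=0$. Also define
\[
y_j(n)=\Big(\sum_{i\in I_j}\frac{W_i^2}{\la n-i\ra^{2a}}\Big)^{s/2}.
\]
The next lemma is a block version of the self-avoiding walk expansion; see \cite{AW15,DMR24} for single sites.

\begin{lem}\label{lem:paths}
There is a constant $C_*$, depending only on $s$ and $\delta$, such that
\[
\E'\|P_nK\cT^\cJ KP_m\|_2^s\le\sum_{r\ge0}C_*^{r+1}\sum_{j,l}y_j(n)\,(\kappa^r)_{jl}\,y_l(m).
\]
\end{lem}
\begin{proof}
Write $M_{jl}=\Pi_jM\Pi_l$. For distinct $j,l\in\cJ$, the Schur complement formula and \eqref{eq:Tmatrix} give
\begin{equation}\label{eq:schur}
\cT^\cJ_{jj}=\big(\Theta_{jj}-R^{\cJ\setminus\{j\}}_{jj}\big)^{-1},\qquad\cT^\cJ_{jl}=\cT^\cJ_{jj}\sum_{i\in\cJ\setminus\{j\}}K_{ji}\cT^{\cJ\setminus\{j\}}_{il}.
\end{equation}
Iterating the second identity, we write $P_nK\cT^\cJ KP_m$ as the finite sum, over sequences $(j_0,\dots,j_r)$ of distinct blocks of $\cJ$, of
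\[
P_nK\,\cT^{(0)}K_{j_0j_1}\cT^{(1)}\cdots K_{j_{r-1}j_r}\cT^{(r)}KP_m,\qquad\cT^{(i)}=\cT^{\cJ\setminus\{j_0,\dots,j_{i-1}\}}_{j_ij_i}.
\]

Only $\cT^{(0)}$ depends on the variables $t_n$ in the block $I_{j_0}$. By \eqref{eq:schur}, it has the form $(\Theta-\Gamma)^{-1}$, where $\Im\Gamma\ge0$ and $\Gamma$ does not depend on these variables. Average over them, using Lemma~\ref{lem:average} and \eqref{eq:uniform}. The $s$th power of the Hilbert--Schmidt norm of the product is then replaced by at most
\[
C_*\|P_nK\Pi_{j_0}W\|_2^s\,\|WK_{j_0j_1}\cT^{(1)}\cdots\cT^{(r)}KP_m\|_2^s.
\]
Next average over $I_{j_1}$, with $M_1=WK_{j_0j_1}$, and continue along the path. By \eqref{eq:K}, the final bound is
\[
C_*^{r+1}y_{j_0}(n)\,\kappa_{j_0j_1}\cdots\kappa_{j_{r-1}j_r}\,y_{j_r}(m).
\]
Since $\|\cdot\|_2^s$ is subadditive, summing over the paths proves the lemma.
\end{proof}

\subsection{Summing the paths}
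The row sums of $\kappa$ need not be small, because a long block is close to many short ones. We use a weighted $\ell^2$ norm instead. For $L\ge1$, put $h_j=(x_j\vee L)^\nu$.

\begin{lem}\label{lem:norm}
If $w$ is a sufficiently large deterministic integer, then almost surely there is an $\cF$-measurable $L$ for which the matrix $(C_*h_j\kappa_{jl}/h_l)$ has norm at most $\frac12$ on $\ell^2$.
\end{lem}
\begin{proof}
Let $j\ne l$, and put $D_{jl}=\dist(I_j,I_l)>2w$ and $\lambda_{jl}=|I_l|\wedge D_{jl}$. If $n\in I_j$ and $m\in I_l$, there is a cut point between $n$ and $m$, so $d_n,d_m\le|n-m|$. Writing $D=D_{jl}$ and using $b>1$, we obtain
\[
\kappa_{jl}^{2/s}\le\sum_{n\in I_j}\sum_{m\in I_l}|n-m|^{-2b}\le D^{-2b}\sum_{0\le i<|I_j|}\Big(1+\frac iD\Big)^{-b}\sum_{0\le i<|I_l|}\Big(1+\frac iD\Big)^{-b}\le C\frac{\lambda_{lj}\lambda_{jl}}{D^{2b}}.
\]
Hence $\kappa_{jl}\le C(\lambda_{jl}\lambda_{lj})^{1/2}D_{jl}^{-bs}$. The $\lambda_{jl}$ points of $I_l$ nearest to $I_j$ are within distance $2D_{jl}$ of it. Since $bs>1$,
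\[
\sum_{l\ne j}\lambda_{jl}D_{jl}^{-bs}\le C\sum_{d>2w}d^{-bs}\le Cw^{1-bs}.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{j,l}\kappa_{jl}|f_jf'_l|\le C\Big(\sum_{j\ne l}|f_j|^2\lambda_{jl}D_{jl}^{-bs}\Big)^{1/2}\Big(\sum_{j\ne l}|f'_l|^2\lambda_{lj}D_{jl}^{-bs}\Big)^{1/2}.
\]
So $\|\kappa\|\le Cw^{1-bs}$, with a constant that does not depend on the positions of the cut points. Fix $w$ so that Lemma~\ref{lem:cut} applies and $2^\nu C_*\|\kappa\|\le\frac14$.

The entries with $x_j\le2(x_l\vee L)$ have $h_j\le2^\nu h_l$, so they form a matrix of norm at most $\frac14$. For the remaining entries, \eqref{eq:geometry} gives $D_{jl}\ge x_j/4$ when $L$ is large, and then $\kappa_{jl}\le C'x_j^{-as+\tau}$. Each value of $x_j$ occurs at most twice, and $\nu<as-\frac12$. The squared Hilbert--Schmidt norm of this part of the matrix is therefore at most
\[
C'\sum_l\ \sum_{j:\,x_j>2(x_l\vee L)}\frac{x_j^{2\nu-2as+2\tau}}{(x_l\vee L)^{2\nu}}\le C'\sum_l(x_l\vee L)^{1-2as+2\tau}\le C'L^{2-2as+2\tau}.
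\]
As $as>1$, this tends to $0$ as $L\to\infty$.
\end{proof}

\begin{prop}\label{prop:green}
For every $E\in\R$, $m\in\Z$ and $\theta\in(0,a-1)$, almost surely
\begin{equation}\label{eq:green}
\liminf_{N\to\infty}\|\mathsf x^\theta R(E+\ii/N)P_m\|_2<\infty.
\end{equation}
\end{prop}
\begin{proof}
Take $E_0=|E|+1$. By \eqref{eq:geometry} and $(a-\theta)s>1$, with $C'$ now also depending on $m$,
\[
y_l(m)\le C'x_l^{-as+\tau},\qquad\bar y_j:=\sum_n\la n\ra^{\theta s}y_j(n)\le C'x_j^{\theta s+\tau}.
\]
By \eqref{eq:param}, both $(h_ly_l(m))_l$ and $(\bar y_j/h_j)_j$ belong to $\ell^2$. Combining \eqref{eq:K}, \eqref{eq:Tmatrix} and Lemmas~\ref{lem:paths} and~\ref{lem:norm}, we get
\[
\sum_n\la n\ra^{\theta s}\,\E'\|P_nR^\cJ P_m\|_2^s\le\sum_n\frac{\la n\ra^{\theta s}}{\la n-m\ra^{as}}+2C_*\|\bar y/h\|_{\ell^2}\|hy(m)\|_{\ell^2}<\infty.
\]
The right side does not depend on $\cJ$ or $z$. The Hilbert--Schmidt norm is lower semicontinuous under strong convergence, so Fatou's lemma gives the same bound with $R(z)$ in place of $R^\cJ$. Since
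\[
\|\mathsf x^\theta R(z)P_m\|_2^s\le\sum_n\la n\ra^{\theta s}\|P_nR(z)P_m\|_2^s,
\]
a second application of Fatou's lemma proves \eqref{eq:green}.
\end{proof}

\subsection{Pure point spectrum}
We finish with the argument of Simon and Wolff \cite{SW86}, in its form for relatively compact perturbations \cite{How87,CH94}.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Fix $m$ and $\theta$, and write $P=P_m$. By Fubini's theorem, almost surely \eqref{eq:green} holds for Lebesgue-almost every $E$. Condition on $\sH$ and $(g_n)_{n\ne m}$, and choose one value of $g_m$ for which this is true. Call the resulting operator $H^0$. By (a), the other values of $g_m$ give the operators $H^v=H^0+vP$. We write $R^v(z)$ for their resolvents.

Let $\mathcal G$ be the set of energies at which $H^0$ satisfies \eqref{eq:green} and has no eigenvalue. Its complement is Lebesgue null. The law of $g_m$ is absolutely continuous, so by \eqref{eq:specav} we may restrict attention to those $v$ for which
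\begin{equation}\label{eq:carried}
\mathbf 1_{\R\setminus\mathcal G}(H^v)P=0.
\end{equation}

Let $E\in\mathcal G$. By the spectral theorem, $\|R^0(E+\ii\eta)P\|_2$ increases as $\eta\downarrow0$, and its limit is finite by \eqref{eq:green}. Hence $R^0(E+\ii\eta)P$ converges in Hilbert--Schmidt norm to an operator $Q$ with $(H^0-E)Q=P$. Moreover, $\|\mathsf x^\theta Q\|_2<\infty$. The operator $PQ$ is compact on $\ran P$, so there are two cases.

If $1+vPQ$ has a nonzero null vector $f\in\ran P$, then $Qf$ is an eigenvector of $H^v$ with eigenvalue $E$. This can happen for only countably many $E$. Otherwise $1+vPQ$ is invertible, and
\[
R^v(E+\ii\eta)P=R^0(E+\ii\eta)P\big(1+vPR^0(E+\ii\eta)P\big)^{-1}
\]
remains bounded as $\eta\downarrow0$. In that case, the spectral measure $\mu_f$ of $H^v$ at any $f\in\ran P$ satisfies $\int(\lambda-E)^{-2}\mu_f(\dif\lambda)<\infty$. But this integral is infinite for $\mu_f$-almost every $E$, because $\liminf_{\eta\downarrow0}\mu_f([E-\eta,E+\eta])/\eta>0$ for $\mu_f$-almost every $E$. Together with \eqref{eq:carried}, this shows that $\mu_f$ is carried by a countable set.

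Now suppose that $H^v\psi=E\psi$ and $P\psi\ne0$. Then $E\in\mathcal G$ by \eqref{eq:carried}, and
\[
\psi=-vR^0(E+\ii\eta)P\psi-\ii\eta R^0(E+\ii\eta)\psi.
\]
The last term vanishes as $\eta\downarrow0$, since $E$ is not an eigenvalue of $H^0$. Thus $\psi=-vQP\psi$, and $\|\mathsf x^\theta\psi\|<\infty$.

Almost surely, these conclusions hold for all $m$ and all rational $\theta\in(0,a-1)$ simultaneously. The ranges of the $P_m$ span the Hilbert space, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Changing the sign of the operator if necessary, we may assume that the support of the density is unbounded above. Let $P_n$ be the coordinate projections, and take $\sH(V)=h_0+V$ and $X_n=0$. The matrix $h_0$ is bounded and the finitely supported vectors form a common core, which gives (a). If $V_n\ge A$ for all $n$, expanding $(V+h_0-z)^{-1}$ around $V^{-1}$ gives (b), as at the end of the proof of Proposition~\ref{prop:resolvent}. So Theorem~\ref{thm:criterion} applies.
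\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertions about self-adjointness and convergence are contained in Proposition~\ref{prop:coeff} and Corollary~\ref{cor:conv}.

Put $g_n=\xi(\mathbf 1_{[n,n+1)})$. These are i.i.d.\ Gaussian variables, independent of $\xi-g$, where $g$ is viewed as a step function. Let $\tilde g$ be an independent copy of $g$, and put $\tilde\xi=\xi-g+\tilde g$. This is a white noise independent of $g$, and $\tilde g_n=\tilde\xi(\mathbf 1_{[n,n+1)})$. Let $\widetilde H(V)$ and $\widetilde X_n$ be the objects of Section~\ref{sec:analytic} built from $\tilde\xi$, and define
\[
\sH(V)=\widetilde H(V-\tilde g),\qquad X_n=\widetilde X_n+\tilde g_n.
\]
Since $\xi_\eps=\tilde\xi_\eps+\rho_\eps*(g-\tilde g)$, Corollary~\ref{cor:conv} shows that $H=\sH(g)$ almost surely. Propositions~\ref{prop:sa}, \ref{prop:resolvent} and~\ref{prop:coeff} verify the hypotheses of Theorem~\ref{thm:criterion} with $a=1+\alpha$. This gives the eigenbasis and the decay of the eigenfunctions.

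It remains to identify the spectrum. Fix $E\in\R$ and $\eta>0$. If $H\psi=\lambda\psi$ and $\|\psi\|=1$, then
\[
\|(H+t\mathbf 1_{[-N,N)}-E)\psi\|<\eta
\]
for a rational $t$ close to $E-\lambda$ and a large integer $N$. So there are deterministic $t$ and $N$ such that, with positive probability, $\sH(g+t\mathbf 1_{[-N,N)})$ has spectrum in $(E-\eta,E+\eta)$. The laws of $g+t\mathbf 1_{[-N,N)}$ and $g$ are equivalent. Hence $H$ itself has spectrum in this interval with positive probability. That event is invariant under translations of the noise, so by ergodicity it has probability one. Letting $E$ and $\eta$ range over the rationals completes the proof.
\end{proof}

\end{document}
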